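\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\Pc}{\mathcal P}
\newcommand{\bu}{\mathbf u}
\newcommand{\bn}{\mathbf n}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\Gsh}{\Gamma_{\rm shock}}

\begin{document}

\title[Detached shocks past a blunt cone]{Detached Shocks for Three-Dimensional\\
Supersonic Potential Flow past a Blunt Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the existence of global detached shocks in three space dimensions, for
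steady supersonic potential flow past a prescribed blunt body of revolution that
coincides with a circular cone far downstream. The Mach number is arbitrary. The
only condition on the cone angle is that the sharp cone carry an attached conical
shock with subsonic flow behind it. For every sufficiently large stand-off
distance we obtain a smooth shock, followed by a smooth and uniformly subsonic
flow that converges at infinity to the strong conical flow. The proof combines
the Leray--Schauder degree with a monotonicity property: the velocity cannot
reach the hodograph curve of the conical flow.
\end{abstract}

\maketitle

\section{Introduction}

A blunt body in a uniform supersonic stream is preceded by a curved shock that
stands off from it. The position of the shock is unknown, the flow behind it has
a stagnation point, and there is no explicit solution to perturb. The existence of
such flows is a classical problem of gas dynamics; see Courant--Friedrichs
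\cite{CF}.

The known existence theorems concern planar flow. Chen--Christoforou--Jegdi\'c
\cite{CCJ} found detached shocks ahead of a sharp wedge in a bounded domain.
Bae--Xiang \cite{BX} obtained global solutions past a blunt wedge at large Mach
number, and Elling \cite{E} recently constructed blunt wedges with bow shocks of
weak type (see \S3.1). In three dimensions the theory deals with pointed bodies
and attached shocks, mostly by perturbing the conical flows of Busemann \cite{Bu}
and Taylor--Maccoll \cite{TM}; see for example \cite{ChF,CXY,LL}. To our knowledge,
no global detached shock has been constructed in three dimensions.

In this paper we construct such shocks for a prescribed blunt cone, at every
supersonic Mach number and in the whole range of cone angles for which a subsonic
conical far field exists. The strategy comes from the work of Bae--Chen--Feldman
\cite{BCF} on Prandtl--Meyer reflection; see also \cite{CFb,EL}. There, inequalities
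for the first derivatives of the potential fix the geometry of the shock and give
ellipticity. The Hopf lemma makes them strict, so that they survive a large
homotopy, and the Leray--Schauder degree yields a solution.

The inequalities in \cite{BCF} are linear in the velocity. Here we need a nonlinear
one, because the far field is not constant and a cone may be wider than any angle
through which a plane shock can turn the flow. We confine the velocity to a
nonconvex region bounded in part by the hodograph curve of the conical flow (see
\S4.1). This inequality becomes an equality at infinity, so it is not an open
condition. We therefore solve a truncated problem in which gas may leak through
the wall wherever the inequality is about to fail (see \S4.3), and then prove that
no leakage occurs (see \S4.4). The far field is identified by a sliding argument
(see \S5).

Other ingredients are borrowed as well. The first-order system for speed and flow
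angle is classical \cite{Be}, and the analysis of extrema along the shock polar
appears in \cite{FLY}. The partial hodograph transform is that of \cite{KN}. The
family of solutions lying on one side of a conical one is analogous to the
foliation of Hardt--Simon \cite{HS}.

\section{Mathematical Formulation for the Problem}

Steady potential flow of a polytropic gas with exponent $\gamma>1$ is governed by
\begin{equation}\label{pot}
\operatorname{div}(\rho\nabla\vp)=0,\qquad
c^2=\rho^{\gamma-1}=1+\tfrac{\gamma-1}{2}\big(u_\infty^2-|\nabla\vp|^2\big).
\end{equation}
Points of $\R^3$ are written $(x,Y)\in\R\times\R^2$, and $y=|Y|$. The incoming flow
$\vp_\infty=u_\infty x$ has density and sound speed $1$, so $u_\infty>1$ is its Mach
number. The body is $\mathcal B=\{x\ge b(y)\}$, where $\theta_w\in(0,\frac\pi2)$ and
\begin{equation}\label{body}
b\in C^\infty(\R)\text{ is even},\qquad b'>0\text{ for }y>0,\qquad
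b(y)=y\cot\theta_w\text{ for }y\ge1 .
\end{equation}
It need not be convex. We put $\Theta_b(y)=\operatorname{arccot}b'(y)$.

\begin{problem}[Boundary Value Problem]\label{P1}
Find a weak solution of \eqref{pot} in $\R^3\setminus\mathcal B$ that satisfies the
slip condition on $\partial\mathcal B$, equals $\vp_\infty$ ahead of a single entropy
shock disjoint from $\mathcal B$, is uniformly subsonic behind it, and tends to a
conical flow at infinity.
\end{problem}

The main step is to solve the following problem, in which the stand-off distance
$d$ is prescribed.

\begin{problem}[Free Boundary Problem]\label{P2}
Given $d>0$, find an even function $f<b$ with $f(0)=b(0)-d$, and an axisymmetric
function $\vp$ in $\Omega=\{f(y)<x<b(y)\}$, such that
\begin{itemize}
\item[(i)] \eqref{pot} holds in $\Omega$;
\item[(ii)] $\vp=\vp_\infty$, $\rho\,\partial_\nu\vp=\partial_\nu\vp_\infty$, and $\rho>1$ on
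$\Gsh=\{x=f(y)\}$;
\item[(iii)] $\partial_\nu\vp=0$ on $\partial\mathcal B$.
\end{itemize}
Here $\nu$ is the unit normal pointing into $\Omega$.
\end{problem}

We mostly work in the meridian half-plane $X=(x,y)$, with polar coordinates
$(r,\omega)$. Let $e_\omega=(\cos\omega,\sin\omega)$, and let $J$ be the counterclockwise
rotation by $\pi/2$. Write
\[
\nabla\vp=\bu=(u,v)=q\,e_\theta,\qquad \tau=\ln q,\qquad W=(\theta,\tau),\qquad
A=I-\frac{\bu\otimes\bu}{c^2}.
\]
The matrix $A$ has eigenvectors $e_\theta,Je_\theta$ with eigenvalues $1-M^2,1$, where
$M=q/c$. For $y>0$, equation \eqref{pot} is the case $t=1$ of the system
\begin{equation}\label{uv}
u_y=v_x,\qquad A:\nabla\bu+\frac{t\,v}{y}=0 .
\end{equation}
Where $q>0$, this is equivalent to
\begin{equation}\label{sys}
J\nabla\theta=A\nabla\tau+\frac ty\sin\theta\,e_\theta .
\end{equation}
The parameter $t\in[0,1]$ is used only in a homotopy. We identify a state $\bu\ne0$
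with $W$.

\subsection*{The shock polar}
A shock of slope $f'=\ka=\cot\sigma$, with $0\le\ka<\sqrt{u_\infty^2-1}$, has a unique
downstream state $W^\ka=(\theta^\ka,\tau^\ka)$ with $\rho>1$. This state is smooth in
$\ka$ and satisfies $v=\ka(u_\infty-u)$ and $0\le\theta^\ka<\sigma$. Moreover
$d\theta^\ka/d\ka>0$ at $\ka=0$, and $d\tau^\ka/d\ka>0$ for $\ka>0$. The state is subsonic
exactly when $\ka$ is less than a number $\ka_{\rm son}$. These facts are standard; see
\cite{EL} or \cite[\S4]{E}.

\subsection*{Conical flows}
A velocity field $\bu(\omega)$ solves \eqref{uv} with $t=1$ if and only if
\begin{equation}\label{TM}
\bu'=-qS\,Je_\omega,\qquad
S=\frac{\sin\theta}{\sin\omega\,\big(AJe_\omega\cdot Je_\omega\big)} .
\end{equation}
Equivalently, $\theta'=-S\cos(\omega-\theta)$ and $\tau'=S\sin(\omega-\theta)$.

For $0\le\ka<\ka_{\rm son}$, solve \eqref{TM} in the direction of decreasing $\omega$,
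starting from $W^\ka$ at $\omega=\sigma$, and call the solution $\bu_\ka(\omega)$. Let $\ka>0$.
As long as $\theta<\omega$, the angle $\theta$ increases and $q$ decreases, so the flow
stays subsonic. Hence $\omega-\theta$ has a first zero $\theta_c(\ka)\in(\theta^\ka,\sigma)$,
and this zero is simple. The result is the flow past the sharp cone of half-angle
$\theta_c(\ka)$. The function $\theta_c$ is continuous. Since $\bu_0$ is constant with
$\theta=0$, continuous dependence gives $\theta_c(0+)=0$; we set $\theta_c(0)=0$. Our
hypothesis on the cone is
\begin{equation}\label{H}
\theta_w=\theta_c(\ka)\quad\text{for some }\ka\in(0,\ka_{\rm son}).
\end{equation}
Let $\ka_*=\cot\sigma_*$ be the smallest such $\ka$. The flow $\bu_*=\bu_{\ka_*}$ is the
\emph{strong conical flow}. By construction,
\begin{equation}\label{min}
\theta_c(\ka)<\theta_w\ \text{ for }0\le\ka<\ka_*,\qquad \ka_*<\cot\theta_w .
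\end{equation}

Denote by $W_n=(0,\tau_n)$ the normal shock state $W^0$. Denote by
$W_s=(\theta_s,\tau_s)$ and $W_b=(\theta_w,\tau_b)$ the values of $\bu_*$ on its shock and on
the cone, with speeds $q_s$ and $q_b$. The hodograph curve of $\bu_*$ is a smooth graph
$\tau=T(\theta)$ over $[\theta_s,\theta_w]$, with $T'=-\tan(\omega-\theta)$. It is also a graph
$v=V(u)$ with $V'=-\cot\omega$, and \eqref{TM} gives Busemann's equation
\begin{equation}\label{Bus}
VV''=A\bn\cdot\bn,\qquad \bn=(1,V').
\end{equation}
Extend $T$ by the constants $\tau_s$ for $\theta<\theta_s$ and $\tau_b$ for $\theta>\theta_w$.
Then $T$ is Lipschitz and nonincreasing. Define
\[
F(W)=\tau-T(\theta),\qquad \K=\{W:\ 0<\theta<\tfrac\pi2,\ F(W)<0\}.
\]
All states in $\ol\K$ have $q\le q_s$, so they are uniformly subsonic.

\begin{lemma}\label{polar}
If $0<\ka<\ka_*$, then $W^\ka\in\K$.
\end{lemma}

\begin{proof}
We have $0<\theta^\ka<\theta_w$ and $\tau^\ka<\tau_s$, so we may assume
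$\theta^\ka>\theta_s$. By \eqref{TM}, $\bu_*\cdot e_{\sigma_*}\ge u_\infty\cos\sigma_*$ on the
hodograph curve. The velocity of $W^\ka$ is $(u_\infty,0)-l(\sin\sigma,-\cos\sigma)$ with
$l>0$. Its component along $e_{\sigma_*}$ is
$u_\infty\cos\sigma_*-l\sin(\sigma-\sigma_*)<u_\infty\cos\sigma_*$. Its speed is therefore less
than that of the point on the curve with the same direction.
\end{proof}

\section{Results}

\subsection{Known Results}
The two global results closest to ours concern planar potential flow past a
symmetric convex blunt wedge. Bae--Xiang \cite{BX} prescribe the wedge. For
sufficiently large Mach number they find a detached shock that tends to the strong
oblique shock at infinity. Elling \cite{E} prescribes the Mach number and constructs
infinitely many wedges that admit subsonic flows behind bow shocks of weak type at
infinity. There the shape of the body is part of the solution.

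\subsection{New Results}
The theorems below are three-dimensional, and both the body and the Mach number are
prescribed.

\begin{theorem}\label{T1}
Let $\gamma>1$ and $u_\infty>1$, and assume \eqref{body} and \eqref{H}. There is $d_0>0$
such that, for every $d\ge d_0$, Problem \ref{P2} has a solution with the following
properties:
\begin{itemize}
\item[(i)] $f\in C^\infty(\R)$, and $\vp\in C^\infty(\ol\Omega)$ as a function of three variables.
\item[(ii)] $0<f'(y)<\ka_*$ for $y>0$.
\item[(iii)] The nose $(b(0),0)$ is the only stagnation point in $\ol\Omega$, and $W\in\K$ in
$\Omega\cap\{y>0\}$. In particular $q\le q_s$, and \eqref{pot} is uniformly elliptic.
\end{itemize}
\end{theorem}

These properties determine the far field. We continue $\bu_*(\omega)$ by its value at
$\sigma_*$ for $\omega>\sigma_*$.

\begin{theorem}\label{T2}
Every solution of Problem \ref{P2} with properties {\rm(i)--(iii)} satisfies
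\[
\lim_{y\to\infty}f'(y)=\ka_*,\qquad
\lim_{R\to\infty}\ \sup_{\Omega\cap\{r\ge R\}}|\bu-\bu_*(\omega)|=0 .
\]
\end{theorem}

Extending $\vp$ by $\vp_\infty$ ahead of the shock, we obtain the following.

\begin{theorem}\label{T3}
For all $\gamma>1$, $u_\infty>1$, and $b$ as in \eqref{body}, Problem \ref{P1} has an
axisymmetric solution, with an axisymmetric conical limit, if and only if \eqref{H}
holds. In that case there is one for each stand-off distance $d\ge d_0$.
\end{theorem}

The necessity of \eqref{H} is immediate, since the limit is a subsonic conical flow
past the cone of half-angle $\theta_w$.

\begin{remark}
Condition \eqref{H} holds for every $\theta_w<\theta^*:=\sup_{\ka<\ka_{\rm son}}\theta_c(\ka)$, and
also for $\theta_w=\theta^*$ if the supremum is attained. We do not assume
$\theta_c'(\ka_*)\ne0$. The angle $\theta^*$ exceeds the detachment angle of a plane wedge,
because the plane detachment state is subsonic and $\theta_c(\ka)>\theta^\ka$.
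\end{remark}

\begin{remark}
Some lower bound on $d$ is needed. Let $j$ be the maximum of $\rho q$. If $f'\ge0$, the
mass balance inside the cylinder of radius $y$ gives
$\pi u_\infty y^2\le2\pi yj\,(b(y)-f(0))$. Hence
$d\ge\sup_y\{u_\infty y/(2j)-b(y)+b(0)\}>0$. We do not determine the least possible
$d$, and we make no claim about uniqueness or about flows with a supersonic region
behind the shock.
\end{remark}

\section{Proof of Theorem \ref{T1}}

\subsection{Monotonicity Property and Its Consequences}

\begin{lemma}\label{mono}
Let $t\in[0,1]$, and let $W$ be a smooth solution of \eqref{sys} with values in $\ol\K$
in a connected open set $U\subset\{y>0\}$.
\begin{itemize}
\item[(a)] Either $W(U)\subset\K$ or $W(U)\subset\partial\K$.
\item[(b)] Let $W(U)\subset\K$. Let $X_0\in\partial U\cap\{y>0\}$ be a point near which
$\partial U$ and $W$ are smooth, with unit tangent $\bl$ and $\partial_{\bl}W(X_0)=0$. Then
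$\theta(X_0)\ne0$. If $\bl$ is parallel to $e_{\sigma_*}$, then also $W(X_0)\ne W_s$.
\end{itemize}
\end{lemma}

\begin{proof}
Each point of $\partial\K$ is a zero of one of the functions
\[
G=-u,\qquad -v,\qquad q^2-q_s^2,\qquad q^2-q_b^2,\qquad v-V(u),
\]
chosen so that $G<0$ on $\K$ near that point. We use the last function on the whole
closed hodograph curve, with $V$ continued slightly past both ends by \eqref{TM}. This
is legitimate because $\tau$ increases along both continuations, which therefore lie
outside $\ol\K$.

Differentiating \eqref{uv} gives $\mathcal Lu=0$ and $\mathcal Lv=tv/y^2$, with the same
operator $\mathcal L=A:\nabla^2+\mathbf b\cdot\nabla$ and locally bounded $\mathbf b$. We
claim that, locally, $G=G(\bu(X))$ satisfies
\begin{equation}\label{sub}
\mathcal LG\ge-C(|G|+|\nabla G|).
\end{equation}
This is clear for $-u$ and $-v$, and $\mathcal Lq^2\ge0$. For $G=v-V(u)$ we have
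\[
\mathcal LG=\frac{tv}{y^2}-V''A\nabla u\cdot\nabla u .
\]
Since $u_y=v_x$, we have $\nabla\bu=u_x\,\bn\otimes\bn+O(|\nabla G|)$. Then \eqref{uv} gives
$u_x\,A\bn\cdot\bn=-tv/y+O(|\nabla G|)$. By \eqref{Bus},
\[
\mathcal LG=\frac{tv}{y^2}-\frac{t^2v^2\,V''}{y^2\,A\bn\cdot\bn}+O(|\nabla G|)
=\frac{t(1-t)v}{y^2}+O(|G|+|\nabla G|),
\]
which proves \eqref{sub}. By the strong maximum principle, the relatively closed set
$\{X\in U:W(X)\in\partial\K\}$ is open. This proves (a).

For (b), the matrix $\nabla\bu(X_0)$ is symmetric and annihilates $\bl$, so it is a
multiple of $J\bl\otimes J\bl$. If $\theta(X_0)=0$, it vanishes by \eqref{uv}, and
$\nabla G(X_0)=0$ for $G=-v$. If $W(X_0)=W_s$ and $\bl\parallel e_{\sigma_*}$, then for
$G=v-V(u)$ we have $\nabla G(X_0)=(\nabla\bu)\,e_{\sigma_*}/\sin\sigma_*=0$. Both conclusions
contradict the Hopf lemma for \eqref{sub}.
\end{proof}

\subsection{Elliptic Estimates}
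Call a system for $Z=(Z_1,Z_2)$ \emph{elliptic} if it can be written as
\begin{equation}\label{lin}
J\nabla Z_1=\mathbb A\nabla Z_2+\mathbf g,
\end{equation}
with $\mathbf g$ bounded and $\mathbb A$ measurable, bounded, and uniformly positive
definite. The matrix $\mathbb A$ need not be symmetric. Equivalently, the solutions of the
homogeneous system form at each point a plane of matrices on which
$|\nabla Z|^2\le\Lambda\det\nabla Z$. Ellipticity is thus preserved by
orientation-preserving bi-Lipschitz changes of $X$, and by orientation-preserving
changes of $Z$ with bounded derivative and bounded inverse derivative. Each component
of $Z$ solves a scalar uniformly elliptic equation in divergence form. System
\eqref{sys} is elliptic for $W\in\ol\K$, with $|\mathbf g|\le1/y$. We use four standard
facts.

\smallskip
\noindent(E1) Let $Z\in H^1$ solve \eqref{lin} in the unit disc, or in a half-disc with
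one component vanishing on the diameter. Then, on the concentric set of half the radius,
\[
[Z]_{C^\eta}+\|\nabla Z\|_{L^2}\le C(\|Z_1\|_{L^2}+\|\mathbf g\|_{L^\infty}),
\]
where $C$ and $\eta>0$ depend only on the ellipticity. Indeed, reflect the vanishing
component oddly and the other evenly. The De Giorgi--Nash estimate
\cite[Theorem 8.24]{GT} applies to $Z_1$. Caccioppoli's inequality then gives
$\int_{B_\varrho}|\nabla Z|^2\le C\varrho^{2\eta}$, and Morrey's theorem applies to $Z_2$.

\smallskip
\noindent(E2) On a square, \eqref{lin} has a unique $H^1$ solution with $Z_2=0$ on one side
and $Z_1=0$ on the other three. It satisfies
$\|Z\|_{H^1}+\|Z\|_{C^\eta}\le C\|\mathbf g\|_{L^\infty}$, and it depends continuously in $H^1$
on $(\mathbb A,\mathbf g)\in L^\infty$. Indeed, the Lax--Milgram theorem solves the mixed
Dirichlet--conormal problem for $Z_1$, and $Z_2$ is its conjugate. Then (E1) applies,
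after two reflections at a corner.

\smallskip
\noindent(E3) If $\mathbb A,\mathbf g\in C^{k,\eta}$, then $Z\in C^{k+1,\eta}$ with local
estimates. This holds in the interior and up to any $C^{k+1,\eta}$ part of the boundary on
which one component vanishes \cite[Chapter 6 and \S8.11]{GT}.

\smallskip
\noindent(E4) In any dimension, let $H$ be a Lipschitz weak solution of
$\operatorname{div}\mathbf B(\nabla H)=0$, with $\mathbf B$ smooth. Assume that $\nabla H$ lies in
a compact convex set on which $D\mathbf B$ is positive definite. Then $H$ is smooth, with
local estimates, in the interior and up to any smooth part of the boundary on which
$\mathbf B\cdot\nu=0$ holds weakly \cite{LU,Li}.

\subsection{The Truncated Problem and the Degree Argument}
Let $d$ be so large that $x_0=b(0)-d$ is negative and $x_0+\ka_*y+3\le b(y)$ for all
$y\ge0$. Let $0<\delta<\frac13$ and $L\ge d$. Let $\mathcal D$ be the smooth domain obtained
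from $\{\delta<y<L,\ x<b(y)\}$ by trimming its two corners within distance $\delta$. We take
$d$ large enough that the upper trimmed arc lies in $\{\theta_w\le\omega<\sigma_*\}$.

For $f\in C^1([\delta,L])$ with $f(\delta)=x_0$ and $0\le f'\le\ka_*$, put
\[
\Omega_f=\mathcal D\cap\{x>f(y)\},\qquad \Gamma=\partial\mathcal D\cap\{x\ge f(y)\}.
\]
Fix a smooth function $\Theta(y)$ with $0\le\Theta\le\Theta_b$, $\Theta=0$ for $y\le2\delta$, and
$\Theta=\Theta_b$ for $y\ge3\delta$. Fix a smooth function $\chi(y)\in[0,1]$ that equals $1$ on
$[2\delta,L/2]$ and vanishes near $\delta$ and $L$.

Near the two ends of the shock we replace the polar by a straight line. Let $\Pc_0$ be
the line through $W_n$ and $W_s$. It is the zero set of
\[
\beta(W)=\tau-\tau_n-\mu_0\theta,\qquad \mu_0=(\tau_s-\tau_n)/\theta_s>0 .
\]
Put $\bar\theta=\max_{\ka\le\ka_*}\theta^\ka<\theta_w$. Choose $\mu>0$ so small that
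$\zeta=\tau+\mu\theta$ has positive derivative along $W^\ka$ for $0\le\ka\le\ka_*$, and that
$\mu<|T'|$ on $[\theta_s,\bar\theta]$. Then $\Pc_0$ and the polar are smooth graphs
$\theta=\vartheta_0(\zeta)$ and $\theta=\vartheta_1(\zeta)$ near the interval $[\zeta_n,\zeta_s]$ between
the values of $\zeta$ at $W_n$ and $W_s$. The slope $\ka$ is a smooth function $\ka(\zeta)$ on
this interval; we extend it by constants.

Let $\lambda$ be $\vartheta_1-\vartheta_0$ times a cutoff that equals $1$ on $[\zeta_n,\zeta_s]$ and is
supported close to it. For $a\in[0,1]$ define
\[
\Phi_a(W)=W-a\lambda(\zeta)(1,-\mu),\qquad
\Pc_a=\Phi_a^{-1}(\Pc_0)=\{\theta=\vartheta_0(\zeta)+a\lambda(\zeta)\}.
\]
The shear $\Phi_a$ preserves $\zeta$ and has Jacobian $1$. We have
\begin{equation}\label{Pa}
\begin{gathered}
\Pc_a\cap\ol\K=\Pc_a\cap\{\zeta_n\le\zeta\le\zeta_s\},\\
\text{and this arc meets $\partial\K$ only at $W_n$ and $W_s$.}
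\end{gathered}
\end{equation}
Indeed, $\theta<0$ on $\Pc_a$ for $\zeta<\zeta_n$, and $\tau>\tau_s$ for $\zeta>\zeta_s$. Between these
values, the cases $a=0,1$ follow from the definition of $\K$ and Lemma \ref{polar}. The
other cases follow because, on a line $\zeta={\rm const}$, the function $F$ decreases for
$\theta\le\theta_s$ and increases on $[\theta_s,\bar\theta]$. For $a=1$ the arc is the true polar.

\begin{proposition}\label{trunc}
There are $f$ as above and $W\in H^1(\Omega_f)\cap C(\ol{\Omega_f})$, with values in $\ol\K$, such
that \eqref{sys} holds with $t=1$ and
\begin{align}
&\max\{\theta-\Theta(y),\,F(W)\}=0 &&\text{on }\Gamma,\label{leak}\\
&W\in\Pc_{\chi(y)},\quad f'=\ka(\zeta) &&\text{on }\{x=f(y)\}.\label{sh}
\end{align}
Moreover, if $X\in\ol{\Omega_f}$ has height $y\in[6\delta,L/4]$, then
\begin{equation}\label{est}
y^\eta[W]_{C^\eta(\Omega_f\cap B_{c_0y}(X))}+\|\nabla W\|_{L^2(\Omega_f\cap B_{c_0y}(X))}\le C,
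\end{equation}
where $C,c_0,\eta>0$ depend only on $\gamma$, $u_\infty$, and $b$.
\end{proposition}

On the body, \eqref{leak} says that the flow is tangent to the wall, except that it may
enter the wall where $W$ lies on the curve $F=0$.

\begin{proof}
\emph{Step 1. Regularization of \eqref{leak}.}
For small $\eps>0$ and a parameter $k\ge0$ put
\begin{align*}
\alpha_0(W,k)&=\max\{\theta-k,\ \min\{\theta,F+\eps\}\}\\
&=\theta-(\theta-F-\eps)^++(\theta-F-\eps-k)^+,\\
\alpha(W,k)&=(\phi*\alpha_0)(W,k)-\tfrac\eps8\tanh(\tau_s-\tau).
\end{align*}
Here $\phi$ is an even mollifier in $W$, on whose support $\theta$ and $F$ change by at most
$\eps/8$ from their values at the center. The function $\alpha$ is smooth, also in $k$,
since $k$ enters as a translation of $\tau$. Its first derivatives are bounded
independently of $\eps$, and
\[
\alpha_\theta\ge0,\qquad\alpha_\tau\ge0,\qquad\alpha_\theta+\alpha_\tau\ge1 .
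\]
The Jacobian of $W\mapsto(\alpha,\beta)$ is $\alpha_\theta+\mu_0\alpha_\tau\ge\min\{1,\mu_0\}$. So this map
is a diffeomorphism of $\R^2$, bi-Lipschitz uniformly in $\eps$ and $k$.

We claim that, for $0\le k\le\max\Theta<\frac\pi2$ and small $\eps$,
\begin{equation}\label{in}
W\in\ol\K\ \text{ and }\ \alpha(W,k)=0\quad\Longrightarrow\quad W\in\K\ \text{ or }\ W=(0,\tau_s).
\end{equation}
Since $\theta-k\le\phi*\alpha_0\le\theta$, we have
$\frac\eps8\tanh(\tau_s-\tau)\le\theta\le k+\frac\eps8<\frac\pi2$. So $\theta=0$ forces $\tau=\tau_s$.
Now suppose $F=0$. If $\theta>\eps/2$, then $\phi*\alpha_0\ge3\eps/8$ and $\alpha>0$. Hence
$\theta\le\eps/2$. Then $\tau=\tau_s$, and near $W$ we have
\begin{equation}\label{floor}
\alpha=\theta-\tfrac\eps8\tanh(\tau_s-\tau).
\end{equation}
This gives $\theta=0$ and proves \eqref{in}.

\emph{Step 2. The iteration map.}
Let $Q=\mathcal D\cap\{x>x_0+\ka_*y\}$. It is bi-Lipschitz equivalent to a square, with its
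left side corresponding to one side. We identify $Q$ with $\Omega_f$ by the map that
preserves $y$, is the identity for $x\ge x_0+\ka_*y+1$, and is affine in $x$ elsewhere. For
$t\in[0,1]$ and $X\in\ol Q$ put $a=t\chi(y)(1+x_0+\ka_*y-x)^+$ and
\[
\Xi(W,X)=\big(\alpha(\Phi_aW,\,t\Theta(y)),\ \beta(\Phi_aW)\big).
\]
Note that $a=0$ on $\Gamma$ and $a=t\chi(y)$ on the left side.

Let $\widehat W\in C(\ol Q;\ol\K)$. Define $f$ by $f(\delta)=x_0$ and $f'=\ka(\zeta(\widehat W))$ on
the left side. Write \eqref{sys} on $Q$, and substitute
\[
\nabla W=(D_W\Xi)^{-1}(\nabla Z-D_X\Xi),
\]
evaluating all coefficients and the source term at $\widehat W$. This gives a linear
elliptic system for $Z$. Its ellipticity constants and right-hand side are bounded
independently of $\widehat W$, $t$, and $\eps$. Solve it by (E2), with $Z_1=0$ on $\Gamma$ and
$Z_2=0$ on the left side. Define $\mathcal F_t(\widehat W)=W$ by $\Xi(W,X)=Z$. Then
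\begin{equation}\label{glob}
\|W\|_{H^1(Q)}+\|W\|_{C^\eta(\ol Q)}\le C_1,
\end{equation}
with $C_1$ independent of $\widehat W$, $t$, and $\eps$. The coefficients depend
continuously in $L^\infty$ on $(t,\widehat W)$. Hence $\mathcal F$ is continuous and compact
into $C(\ol Q;\R^2)$. The iteration set is the bounded open set
\[
\mathcal O=\{W\in C(\ol Q;\R^2):\ W(\ol Q)\subset\K,\ \tau>-C_1-1\}.
\]

\emph{Step 3. There is no fixed point on $\partial\mathcal O$.}
Let $W\in\ol{\mathcal O}$ be a fixed point of $\mathcal F_t$. By the chain rule, $W$ solves
\eqref{sys} in $\Omega_f$. It satisfies $\alpha(W,t\Theta)=0$ on $\Gamma$, and
$W\in\Pc_{t\chi(y)}$ and $f'=\ka(\zeta)$ on the shock. If $W\in C^{k,\eta}$ near a point of the
shock, then $f\in C^{k+1,\eta}$ there. So repeated use of (E3) shows that $W$ and $f$ are
smooth, except possibly at the two ends of the shock.

At these ends $W\in\Pc_0$, and $(0,\tau_s)\notin\Pc_0$. Thus $W\in\K$ there by \eqref{in}.
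Lemma \ref{mono}(a) now gives $W(\Omega_f)\subset\K$.

Suppose that $W\in\partial\K$ at another point of $\Gamma$. Then $W=(0,\tau_s)$ there, and $\tau$
has a maximum along $\Gamma$. By \eqref{floor}, $\partial_{\bl}W=0$. This contradicts
Lemma \ref{mono}(b).

Suppose that $W\in\partial\K$ at another point of the shock. By \eqref{Pa}, $W$ equals $W_n$ or
$W_s$, and $\zeta$ has an extremum along the shock. Since $\lambda(\zeta_n)=\lambda(\zeta_s)=0$,
differentiating $\theta=\vartheta_0(\zeta)+t\chi(y)\lambda(\zeta)$ gives $\partial_{\bl}W=0$. If $W=W_s$,
then $f'=\ka_*$ and $\bl\parallel e_{\sigma_*}$. In both cases Lemma \ref{mono}(b) is
contradicted. Together with \eqref{glob}, this shows $W\in\mathcal O$.

\emph{Step 4. The degree.}
For $t=0$, the map $\Xi$ is independent of $X$ and the linear system is homogeneous, so
$Z=0$. Thus $\mathcal F_0$ is constant. Its value is the point of $\Pc_0$ where
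$\theta=\frac\eps8\tanh(\tau_s-\tau)$, and this point lies in $\K$. Therefore
\[
\deg(I-\mathcal F_1,\mathcal O,0)=\deg(I-\mathcal F_0,\mathcal O,0)=1,
\]
and $\mathcal F_1$ has a fixed point. By \eqref{glob}, a sequence of these fixed points
converges, uniformly and weakly in $H^1$, as $\eps\to0$. The limit satisfies \eqref{sys}
and \eqref{sh}. Since $F\le0\le\theta$, the condition $\alpha=0$ becomes \eqref{leak}.

\emph{Step 5. Proof of \eqref{est}.}
The shock and the body are uniformly Lipschitz graphs over $y$. By \eqref{min} and the
choice of $d$, their distance at height $y$ is at least a fixed multiple of $y$. Also
$y|\Theta_b'(y)|\le C$. Rescale by $y$, flatten the boundary, and apply (E1) to the fixed
points for $\eps>0$. In the interior use $Z=W$. Near the body use
$Z=(\alpha(W,\Theta),\beta(W))$. Near the shock use $Z=(\theta-\lambda(\zeta),\beta(\Phi_1W))$. In each case
$Z_1$ is bounded by a fixed constant, and so is the rescaled right-hand side. The
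estimate passes to the limit $\eps\to0$.
\end{proof}

\subsection{Recovery of the Slip Condition}
We show that the solutions of Proposition \ref{trunc} do not leak, first on the conical
part of the body and then on the nose.

\begin{lemma}\label{cone}
On $\Gamma\cap\{x=b(y),\ y\ge1\}$ we have $\theta=\theta_w$.
\end{lemma}

\begin{proof}
Orient $\Gamma$ so that $\Omega_f$ lies on its left, with unit tangent $\bl$. For $y\ge1$ we
have $\Theta=\theta_w$. Consider a point of $\Gamma$ with $y\ge1$, $\theta<\theta_w$, and
$\theta\ne\theta_s$. By \eqref{leak}, $F=0$ on $\Gamma$ nearby, so $W$ is smooth up to $\Gamma$ there
by (E3). Since $F\le0$ in $\Omega_f$, we have $\nabla F=-gJ\bl$ with $g\ge0$. Put
\[
\mathbf m(\theta,y)=-\frac{\sin\theta\,(Je_\theta+T'e_\theta)}{y\,\big(1+(1-M^2)T'^2\big)},
\]
with $M$ evaluated at $\tau=T(\theta)$. Then $(J-T'A)\mathbf m=y^{-1}\sin\theta\,e_\theta$. With
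$\mathbf p=\nabla\theta-\mathbf m$ and $\mathbf z=\nabla F+T'\mathbf p$, system \eqref{sys} reads
$J\mathbf p=A\mathbf z$. Hence
\[
-g\,\mathbf p\cdot\bl=J\mathbf p\cdot\nabla F=J\mathbf p\cdot\mathbf z=A\mathbf z\cdot\mathbf z\ge0 .
\]
If $g=0$, then $\mathbf z=0$ and so $\mathbf p=0$. In all cases,
\begin{equation}\label{ode}
\partial_{\bl}\theta\le\mathbf m(\theta,y)\cdot\bl .
\end{equation}
The flow angle $\theta_*$ of $\bu_*$ satisfies $\nabla\theta_*=\mathbf m(\theta_*,y)$, because
$F\equiv0$ for that flow.

Suppose that $\theta<\theta_w=\theta_*$ at a point of the conical wall. Follow $\Gamma$ from this
point to $X_1=(\ka_*L,L)$. Before $X_1$ we have $\theta_*\in(\theta_s,\theta_w]$, and $\mathbf m$ is
Lipschitz in $\theta$ on $[\theta_s,\theta_w]$. If $\theta$ first reached $\theta_*$ before $X_1$, then
just before that point \eqref{ode} would give
$\partial_{\bl}(\theta_*-\theta)\ge-C(\theta_*-\theta)$, which is impossible. Therefore
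$\theta(X_1)\le\theta_*(X_1)=\theta_s$.

Since $f(L)<\ka_*L$, the curve $\Gamma$ continues from $X_1$ along a horizontal segment of
positive length to $X_2=(f(L),L)$. There $\bl=(-1,0)$, and
\[
\mathbf m\cdot\bl=\frac{\sin\theta\,(T'\cos\theta-\sin\theta)}{L\,(1+(1-M^2)T'^2)}\le0 .
\]
So $\theta$ is nonincreasing on every subinterval where $\theta<\theta_w$ and $\theta\ne\theta_s$. It
follows that $\theta\le\theta_s$ and $F=0$ on the whole segment. At $X_2$ we also have
$W\in\Pc_0$, so $W(X_2)=W_s$. Thus $\theta$ never drops below $\theta_s$, and $W\equiv W_s$ on the
segment.

Now $\tau\le\tau_s$ in $\Omega_f$, with equality on the segment. The derivation of \eqref{ode}
therefore applies with $T$ replaced by the constant $\tau_s$. It gives
$0=\partial_{\bl}\theta\le-\sin^2\theta_s/L$, a contradiction.
\end{proof}

\begin{proposition}\label{nose}
There are $d_0$ and $R_0\ge3$ such that, for $d\ge d_0$ and $L\ge d$, the solutions of
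Proposition \ref{trunc} satisfy $\theta=\Theta_b$ on the body for $R_0\delta\le y\le L/2$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of solutions with $d_j\to\infty$ and $y_j/\delta_j\to\infty$, where
$y_j$ is the supremum of the heights of the points of the body at which $\theta<\Theta$. By
Lemma \ref{cone}, $y_j\le1$. At the point of the body with height $y_j$ we have $F=0$, and
hence $q\ge q_b$.

Move the nose to the origin and dilate by $1/y_j$. Along a subsequence the bodies converge
to $\{x\ge b_\infty(y)\}$, which is either similar to $\mathcal B$ or the half-space $\{x\ge0\}$.
The shock and the upper boundary recede to infinity. By \eqref{est}, the flows converge
locally uniformly in $\{y>0,\ x\le b_\infty(y)\}$ to a solution of \eqref{sys} with values in
$\ol\K$. On the wall, $\theta$ is at most the wall angle, with equality for $y\ge1$. At the
wall point of height $1$ we have $q\ge q_b$. The potential is Lipschitz, so the axis is
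removable for the weak form of \eqref{pot} in $\R^3$. By (E4), the flow is smooth across
the axis.

We first show that $\bar q=\limsup_{|X|\to\infty}q$ is zero. Rescale along a sequence that
realizes $\bar q$. By (E4) we obtain a solution of \eqref{pot} outside a cone of half-angle
$\theta_w$ or $\pi/2$, with slip away from the vertex. Its speed attains the maximum $\bar q$
at a point with $|X|=1$. Suppose $\bar q>0$. In three variables $q^2$ is a subsolution of the
linearized equation, strictly so where $\nabla^2\vp\ne0$. On the cone $\partial_\nu q=0$, by
\eqref{sys} and the constancy of $\theta$ along the generators. The strong maximum principle
and the Hopf lemma show that $q$ is constant, and then that $\nabla^2\vp=0$. A nonzero constant
axial velocity is not tangent to the cone. Hence $\bar q=0$.

Next let $\psi$ be the Stokes stream function, with $\psi_y=\rho uy\ge0$,
$\psi_x=-\rho vy\le0$, and $\psi=0$ on the axis. From \eqref{sys},
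\[
A:\nabla^2\psi-\frac{\psi_y}{y}=0,\qquad\text{while}\qquad
A:\nabla^2(y^2)-\frac{(y^2)_y}{y}=-\frac{2v^2}{c^2}\le0 .
\]
Along the wall $\psi$ is nondecreasing, and it equals a constant $\psi_1\ge0$ for $y\ge1$.
Integrate $\psi_y$ upward from the axis or the wall and use $\bar q=0$. This gives, for every
$\eps>0$, that $\psi\le\psi_1+\eps y^2$ when $|X|$ is large. By the maximum principle the same
holds everywhere, so $\psi\le\psi_1$. On the other hand, $\psi_x\le0$ gives $\psi\ge\psi_1$ for
$y\ge1$. Thus $\psi$ is constant and $q=0$ for $y\ge1$. This contradicts $q\ge q_b$ at the wall
point of height $1$.
\end{proof}

\subsection{Completion of the Proof}
Fix $d\ge d_0$, and let $\delta\to0$ and $L\to\infty$. The function $W$ is bounded on the shock. So
\eqref{est} gives a subsequence along which $f$ and $W$ converge locally uniformly for
$y>0$, up to the boundary. The limit satisfies $f(0)=b(0)-d$, $0\le f'\le\ka_*$, and $f<b$. It
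solves \eqref{sys} with $t=1$ and has values in $\ol\K$. On the shock $W=W^{f'(y)}$, and on
the body $\theta=\Theta_b$ by Proposition \ref{nose}. By (E3), $f$ and $W$ are smooth for $y>0$.

Let $\vp$ be the potential, normalized so that $\vp=\vp_\infty$ on the shock. It is Lipschitz.
Cutting off near the axis shows that it satisfies \eqref{pot}, the slip condition, and the
mass condition on the shock weakly in $\R^3$. By (E4), $\vp$ is smooth on the axis, including
the nose.

It remains to treat the apex of the shock. The function $w=\vp_\infty-\vp$ vanishes on the
shock, and $w_x\ge u_\infty-q_s>0$. Take $(w,Y)$ as independent variables and write
$x=H(w,Y)$, so that $\nabla w=(1,-H_Y)/H_w$. The field
$\mathbf j=\rho\nabla\vp-\nabla\vp_\infty$ is divergence free and tangent to the shock. Hence $H$
solves $\operatorname{div}\mathbf B(\nabla H)=0$ in $\{w>0\}$, with the conormal condition on
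$\{w=0\}$, where
\[
\mathbf B=H_w\,(\mathbf j\cdot\nabla w,\ \mathbf j_Y)
\]
and $\mathbf j_Y$ is the $Y$-component of $\mathbf j$. Direct differentiation gives
\[
D\mathbf B\,\xi\cdot\xi=\rho A\mathbf z\cdot\mathbf z,\qquad
\mathbf z=\xi_w\nabla w+(0,\xi_Y),
\]
where $A$ is now the $3\times3$ matrix $I-\nabla\vp\otimes\nabla\vp/c^2$. The map
$\nabla\vp\mapsto\nabla H$ is projective, so it takes the ball $\{q\le q_s\}$ to a compact convex
set. By (E4), $H$ is smooth up to $\{w=0\}$. This proves (i).

The nose is a stagnation point, by symmetry and the slip condition. Hence $W\in\K$ at nearby
points of the body, and Lemma \ref{mono}(a) gives $W\in\K$ in $\Omega\cap\{y>0\}$. We have $q>0$
for $y>0$ because $\tau$ is finite. On the axis, $u>0$ by the strong maximum principle in
$\R^3$. This proves (iii). Finally, if $f'$ took the value $0$ or $\ka_*$ at some $y>0$, it would
have an extremum there, and so $\partial_{\bl}W=0$. This contradicts Lemma \ref{mono}(b) and
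proves (ii).\qed

\section{Proof of Theorem \ref{T2}}

Let $E=\{\omega\ge\theta_w\}$ be the closed exterior of the sharp cone. Let $\mathcal S$ be the set
of functions $w=\vp_\infty-\vp$ on $E$, extended by zero ahead of the shock, that come from
solutions of the following kind:
\begin{itemize}
\item the shock $x=f(y)$ has $f(0)=0$ and $0\le f'\le\ka_*$;
\item $\vp$ is smooth up to the shock and the cone, except at the vertex;
\item $\vp$ satisfies (i)--(iii) of Problem \ref{P2} with $b=y\cot\theta_w$, and $W\in\ol\K$.
\end{itemize}
Step 5 in the proof of Proposition \ref{trunc} applies to these flows, with
$Z=(\theta-\Theta_b,\tau)$ near the wall. It also applies for large $y$ to the flows in
Theorem \ref{T2}. With (E3), this shows that $\mathcal S$ is compact. It is also invariant under
scaling. Moreover, every sequence of rescalings $w(RX)/R$, $R\to\infty$, of a solution in
Theorem \ref{T2} has a subsequence converging to an element of $\mathcal S$. The shock slopes and
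the velocities converge locally uniformly away from the vertex, up to the boundary.

For $0\le\ka\le\ka_*$ let $w_\ka=\vp_\infty-X\cdot\bu_\ka(\omega)$ behind the shock $x=\ka y$, and
$w_\ka=0$ ahead of it. By \eqref{min}, $w_\ka$ is defined on $E$. It depends continuously on
$\ka$, and it is strictly increasing in $x$ on its support. It suffices to prove
$\mathcal S=\{w_{\ka_*}\}$. Fix $w\in\mathcal S$.

\smallskip
\emph{Step 1. We have $w\ge w_{\ka_*}$.}
Put $G=w-w_{\ka_*}$, so that $\nabla G=\bu_*-\bu$. Suppose that, for some $\eps,R>0$, the function
$G+\eps y$ has a negative minimum on $\{\theta_w\le\omega\le\sigma_*,\ y\le R\}$. The minimum is not at
the vertex or on $\{\omega=\sigma_*\}$, where $G\ge0$. If $\omega>\theta_w$ at the minimum, then $G_x=0$
and $G_y\le-\eps$. So $u=u_*$ and $v>v_*$. Both $\theta$ and $\tau$ then exceed their values for
$\bu_*$, which gives $F>0$. If $\omega=\theta_w$, differentiation along the generator gives
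$q>q_b$, and again $F>0$. Both conclusions contradict $W\in\ol\K$.

\smallskip
\emph{Step 2. No touching.}
Let $\ka<\ka_*$ and $h\ge0$, and put $w_\ka^h(x,y)=w_\ka(x-h,y)$. Suppose $w\ge w_\ka^h$ in
$E\cap\{y\le R\}$. We claim that
\begin{equation}\label{strict}
w>w_\ka^h\quad\text{on }\operatorname{supp}w_\ka^h\cap\{0<y<R\}.
\end{equation}
Where $w^h_\ka>0$, the difference $w-w_\ka^h$ solves a linear elliptic equation. On the cone its
inward normal derivative is $\bu_\ka\cdot Je_{\theta_w}$, which is negative because the flow angle
of $\bu_\ka$ is at most $\theta_c(\ka)<\theta_w$. So there is no contact on the cone. By the strong
maximum principle there is none in the interior. At a contact point on the shock of $w_\ka^h$
the two shocks are tangent. The two states then agree, contrary to the Hopf lemma. This proves
\eqref{strict}.

The same argument, with the Hopf lemma also on the cone, proves \eqref{strict} for $\ka=\ka_*$
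and $h=0$, unless $w=w_{\ka_*}$.

\smallskip
\emph{Step 3. Comparison.}
Let $\ka<\ka_*$, and suppose $w\ge w_\ka$ on $E\cap\{y=1\}$. Then $w\ge w_\ka$ in $E\cap\{y\le1\}$.
Indeed, $w_\ka^h$ vanishes on this set for large $h$. Decrease $h$. For $h>0$ the support of
$w^h_\ka$ avoids the vertex, and $w\ge w_\ka>w^h_\ka$ on its intersection with $\{y=1\}$. By
\eqref{strict}, no first contact can occur before $h=0$.

\smallskip
\emph{Step 4. Conclusion.}
Let
\[
\mathcal I=\{\ka\in[0,\ka_*):\ \tilde w\ge w_\ka\text{ in }E\text{ for some }\tilde w\in\mathcal S\}.
\]
This set is closed in $[0,\ka_*)$, by the compactness of $\mathcal S$. It is also open. If
$\tilde w\ge w_\ka$, then \eqref{strict} gives $\tilde w\ge w_{\ka'}$ on $E\cap\{y=1\}$ for $\ka'$ near
$\ka$. By Step 3 this holds for $y\le1$. Any blow-up limit of $\tilde w$ at the vertex then shows
that $\ka'\in\mathcal I$.

We have $0\notin\mathcal I$. Otherwise \eqref{strict} would give $\tilde w>0$ at $(0,1)$, so that
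$f(1)<0$. Hence $\mathcal I$ is empty.

If $w\ne w_{\ka_*}$, then Steps 1 and 2 give $w\ge w_{\ka'}$ on $E\cap\{y=1\}$ for $\ka'$ slightly
less than $\ka_*$. As above, this implies $\ka'\in\mathcal I$, a contradiction. Thus
$\mathcal S=\{w_{\ka_*}\}$, and Theorem \ref{T2} follows.\qed

\begin{thebibliography}{99}

\bibitem{BCF} M. Bae, G.-Q. Chen, and M. Feldman, Prandtl--Meyer reflection for supersonic
flow past a solid ramp, \emph{Quart. Appl. Math.} 71 (2013), 583--600; arXiv:1201.0294.

\bibitem{BX} M. Bae and W. Xiang, Detached shock past a blunt body, \emph{Acta Appl. Math.}
188 (2023); arXiv:1909.13281.

\bibitem{Be} L. Bers, \emph{Mathematical Aspects of Subsonic and Transonic Gas Dynamics},
Wiley, 1958.

\bibitem{Bu} A. Busemann, Dr\"ucke auf kegelf\"ormige Spitzen bei Bewegung mit
\"Uberschallgeschwindigkeit, \emph{Z. Angew. Math. Mech.} 9 (1929), 496--498.

\bibitem{ChF} G.-Q. Chen and B. Fang, Stability of transonic shock-fronts in
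three-dimensional conical steady potential flow past a perturbed cone, \emph{Discrete
Contin. Dyn. Syst.} 23 (2009), 85--114.

\bibitem{CFb} G.-Q. Chen and M. Feldman, \emph{The Mathematics of Shock
Reflection-Diffraction and von Neumann's Conjectures}, Princeton University Press, 2018.

\bibitem{CCJ} J. Chen, C. Christoforou, and K. Jegdi\'c, Existence and uniqueness analysis
of a detached shock problem for the potential flow, \emph{Nonlinear Anal.} 74 (2011),
705--720.

\bibitem{CXY} S. Chen, Z. Xin, and H. Yin, Global shock waves for the supersonic flow past a
perturbed cone, \emph{Comm. Math. Phys.} 228 (2002), 47--84.

\bibitem{CF} R. Courant and K. O. Friedrichs, \emph{Supersonic Flow and Shock Waves},
Interscience, 1948.

\bibitem{E} V. Elling, Weak-type bow shocks, arXiv:2611.28698 (2026).

\bibitem{EL} V. Elling and T.-P. Liu, Supersonic flow onto a solid wedge, \emph{Comm. Pure
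Appl. Math.} 61 (2008), 1347--1448.

\bibitem{FLY} B. Fang, L. Liu, and H. Yuan, Global uniqueness of transonic shocks in
two-dimensional steady compressible Euler flows, \emph{Arch. Ration. Mech. Anal.} 207 (2013),
317--345.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of
Second Order}, 2nd ed., Springer, 1983.

\bibitem{HS} R. Hardt and L. Simon, Area minimizing hypersurfaces with isolated
singularities, \emph{J. Reine Angew. Math.} 362 (1985), 102--129.

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems,
\emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 4 (1977), 373--391.

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and Quasilinear Elliptic
Equations}, Academic Press, 1968.

\bibitem{Li} G. M. Lieberman, Boundary regularity for solutions of degenerate elliptic
equations, \emph{Nonlinear Anal.} 12 (1988), 1203--1219.

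\bibitem{LL} W.-C. Lien and T.-P. Liu, Nonlinear stability of a self-similar 3-dimensional gas
flow, \emph{Comm. Math. Phys.} 204 (1999), 525--549.

\bibitem{TM} G. I. Taylor and J. W. Maccoll, The air pressure on a cone moving at high speeds,
\emph{Proc. Roy. Soc. London Ser. A} 139 (1933), 278--311.

\end{thebibliography}
\end{document}
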